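\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\C}{\mathbb{C}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\VV}{\mathbb{V}}
\newcommand{\A}{\mathcal{A}}\newcommand{\M}{\mathcal{M}}\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathfrak{P}}\newcommand{\g}{\mathfrak{g}}\newcommand{\ul}{\underline}

\title[Localization and ideals for quantized quiver varieties]{Localization and two-sided ideals for quantized quiver varieties of arbitrary type}
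\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the localization conjecture of Bezrukavnikov and Losev for dominant complex quantization parameters and arbitrary quivers, which may be wild and may have loops. For all parameters, we determine exactly when the quantized quiver variety is a simple algebra, that is, when every nonzero Harish-Chandra bimodule has full support. We assume that the preprojective algebra has a simple module of the given dimension vector. The main tool is a slice construction over $p$-adic fields, which reduces these questions to integral parameters and quivers without loops.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Quiver varieties}
Let $Q$ be a finite quiver with vertex set $I$, and let $v\in\ZZ_{>0}^I$. Loops and multiple edges are allowed. We treat the framing as part of the quiver: there is a vertex $\infty$ with $v_\infty=1$, joined to each other vertex $i$ by $w_i$ arrows. Write $\alpha_i$ for the coordinate vectors, $(\ ,\ )$ for the symmetrized Tits form, $q(\beta)=\frac12(\beta,\beta)$, and $\beta\cdot\gamma=\sum\beta_i\gamma_i$. The word \emph{root} means positive root.

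Let $R$ be the space of representations of $Q$ on $V=\bigoplus V_i$, where $\dim V_i=v_i$. The group $G=\prod\GL(V_i)$ acts on $\VV=T^*R$ with moment map $\mu$. In this introduction and in Section \ref{s:loc} we assume
\begin{equation}\label{Sigma}
(\beta,v-\beta)\le-2\quad\text{for all }0<\beta<v .
\end{equation}
By \cite{CB01}, this says that $\mu^{-1}(0)$ contains a simple representation, and it implies that $\mu$ is flat.

Put $\PP=\{\lambda\in\C^I\mid\lambda\cdot v=0\}$. Call $\theta\in\PP\cap\ZZ^I$ \emph{generic} if $\theta\cdot\beta\ne0$ for $0<\beta<v$. A representation is $\theta$-semistable if $\theta\ge0$ on the dimension vectors of its subrepresentations. For generic $\theta$, the variety $\M^\theta=\mu^{-1}(0)^{\theta\text{-ss}}/G$ is a symplectic resolution of $\M=\mu^{-1}(0)/\!/G$.

\subsection{Quantizations}
Let $D=D(R)$ be the algebra of differential operators, and let $\Phi:\g\to D$ be the symmetrized quantum comoment map. We view $\lambda\in\PP$ as the character $\sum\lambda_i\tr$ of $\g$, and set
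\[
\mathcal Q_\lambda=D/D\{\Phi(\xi)+\lambda(\xi)\mid\xi\in\g\},\qquad \A_\lambda=\mathcal Q_\lambda^G .
\]
The same reduction over the semistable locus gives a sheaf $\A_\lambda^\theta$ on $\M^\theta$, whose algebra of global sections is $\A_\lambda$ \cite{BL}. Our parameters differ from those of \cite{BL,Wu} by a sign and a shift.

\subsection{Localization and Harish-Chandra bimodules}
\emph{Abelian localization} holds for $(\lambda,\theta)$ if the global section functor $\Gamma$, from coherent $\A_\lambda^\theta$-modules to finitely generated $\A_\lambda$-modules, is an equivalence. For flag varieties, the theorem of Beilinson and Bernstein \cite{BB} says when this happens. Bezrukavnikov and Losev \cite[Section 9]{BL} conjectured that for any quiver it fails exactly on a union of hyperplanes, and likewise for the finiteness of the global dimension of $\A_\lambda$; see also \cite[Section 1.3]{Lo3}. The hyperplanes are to be read off from slices with one unframed vertex. For wild quivers these slices include flower quiver varieties, and no formula for the hyperplanes was proposed.

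Localization holds for $\lambda+N\theta$ when $N\gg0$ \cite{BPW}, and sufficient conditions for exactness of $\Gamma$ are given in \cite{MN2}. Losev proved the conjecture for the Jordan quiver \cite{Lo1} and for finite and affine type $A$ \cite{Lo3}. The latter proof needs a Hamiltonian torus action with finitely many fixed points, which most quiver varieties lack.

A related question is when $\A_\lambda$ has a nonzero Harish-Chandra (HC) bimodule whose support is smaller than $\M$. This happens exactly when $\A_\lambda$ is not simple, because such a bimodule has a nonzero annihilator. For flower quivers, Wu \cite{Wu} classified the HC bimodules with the smallest possible support.

\subsection{Goal and structure of the paper}
Define $\kappa=\kappa_\lambda\in\C^I$ and the \emph{level} $n_\lambda$ by
\[
\kappa\cdot\beta=\lambda\cdot\beta+\tfrac12(v,\beta),\qquad
n_\lambda(\beta)=\kappa\cdot\beta-q(\beta)=\lambda\cdot\beta+\tfrac12(\beta,v-\beta).
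\]
Note that $n_\lambda(0)=n_\lambda(v)=0$ and
\begin{equation}\label{complement}
n_\lambda(\beta)+n_\lambda(v-\beta)=(\beta,v-\beta).
\end{equation}

\begin{definition}
A vector $0<\beta<v$ is a \emph{cut} if $\beta=k\alpha$ and $v-\beta=k'\alpha'$ for roots $\alpha,\alpha'$ and positive integers $k,k'$. It is \emph{integral} if $\alpha,\alpha'$ can be chosen with $\kappa\cdot\alpha,\kappa\cdot\alpha'\in\ZZ$.

The pair $(\lambda,\theta)$ is \emph{admissible} if $n_\lambda(\beta)\ge0$ for every integral cut with $\theta\cdot\beta>0$.

The parameter $\lambda$ is \emph{dominant} if $\kappa\cdot\alpha\notin\ZZ_{<0}$ for every real root $\alpha$ with $2\alpha\le v$.
\end{definition}

Our two main results are as follows.

\begin{theorem}\label{main}
Let $\lambda\in\PP$, and let $\theta$ be generic.
\begin{enumerate}
\item If abelian localization holds for $(\lambda,\theta)$, then the pair is admissible. If the pair is admissible, then $\Gamma$ is exact.
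\item For dominant $\lambda$, abelian localization holds if and only if $(\lambda,\theta)$ is admissible.
\item For dominant $\lambda$, the global dimension of $\A_\lambda$ is infinite if and only if some integral cut satisfies $(\beta,v-\beta)<n_\lambda(\beta)<0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{simple}
Let $\lambda\in\PP$ be arbitrary. Then $\A_\lambda$ is simple if and only if $n_\lambda(\beta)<0$ for every integral cut $\beta$.
\end{theorem}

We do not prove the conjecture for non-dominant $\lambda$, so Theorem \ref{main} does not contain all of the type $A$ result of \cite{Lo3}. In many cases, however, dominance is no restriction. Suppose $\theta_i>0$ for $i\ne\infty$, and suppose $v-\alpha$ is a root for each real root $\alpha\le v/2$, as happens when $w_i\ge v_i$ for all $i\neq\infty$. Then admissibility implies dominance, and we obtain the whole localization locus.

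\begin{example}
Take the flower quiver with $\ell\ge2$ loops, dimension $n\ge2$ and framing $w\geq 1$. All parameters are dominant. Let $c+w/2$ be the component of $\lambda$ at the unframed vertex, and put $b_k=(\ell-1)(n-k)$. Each statement on the left holds if and only if there is $1\le k\le n$ such that $kc\in\ZZ$ and the condition on the right holds.
\[
\begin{array}{ll}
\text{localization fails for $\theta>0$:}&c<b_k;\\
\text{the global dimension is infinite:}&-w-b_k<c<b_k;\\
\text{$\A_\lambda$ is not simple:}&c\ge b_k\text{ or }c\le-w-b_k.
\end{array}
\]
Up to the sign of $c$, the last line with $k=1$ gives the parameters for which \cite{Wu} finds minimally supported bimodules.
\end{example}

Both theorems follow from a translation principle, Theorem \ref{translation}, and are deduced from it in Section \ref{s:loc}. Its proof has two parts.

\subsubsection{Slices over valued fields}
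The restriction functors of \cite{BL,Wu} do not see the denominators of $\lambda$. However, a non-integral rational $\lambda$ is large in some $p$-adic absolute value. After rescaling, $\A_\lambda$ then quantizes a deformed quiver variety in characteristic $p$, and we can take slices there. We construct these slices in Section \ref{s:slice}. In Section \ref{s:red} we use them to remove all denominators and all loops. The rescaled Weyl algebras are those of Ardakov and Wadsley \cite{AW}, and the underlying linear algebra follows Crawley-Boevey \cite{CB03}.

\subsubsection{Integral parameters}
In Section \ref{s:dim} we write the dimension of a finite dimensional module as an Euler number on Nakajima's Lagrangian variety. This is an analogue of the formula of Derksen, Schofield and Weyman \cite{DSW} for semi-invariants. In Section \ref{s:pos} we study when the Euler number is positive. Dominance is used only there.

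\section{Preliminaries}
In Sections 2--6 we only assume
\begin{equation}\label{flat}
(\beta,v-\beta)<0\quad\text{for all }0<\beta<v .
\end{equation}

\subsection{Equivariant modules}
We identify $\chi\in\ZZ^I$ with the character $\prod\det_i^{\chi_i}$. A \emph{$\lambda$-module} is a finitely generated $D$-module $M$ on which $\Phi+\lambda$ integrates to a rational $G$-action. This notion depends only on $\lambda+\ZZ^I$. Let $M^\lambda$ be the space of vectors killed by $\Phi+\lambda$. Then $M^{\lambda+\chi}=(M\otimes\chi)^G$, and $M\mapsto M^\lambda=\Hom(\mathcal Q_\lambda,M)$ is exact. Put $D^\chi=(D\otimes\chi)^G$.

Let $\lambda,\lambda'\in\PP$ with $\chi=\lambda-\lambda'\in\ZZ^I$. Call $(\lambda,\lambda')$ \emph{degenerate} if some $\lambda$-module has $M^\lambda=0$ and $M^{\lambda'}\ne0$. Testing on $M=\mathcal Q_{\lambda'}/D\,(\mathcal Q_{\lambda'})^\lambda$, we see that this is equivalent to
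\begin{equation}\label{ideal}
\A_{\lambda'}/D^{-\chi}D^{\chi}\ne0 .
\end{equation}
All our definitions make sense over any field of characteristic $0$, and are unaffected by field extension.

Call $\lambda$ \emph{distant} if for no $0<\beta<v$ is $n_\lambda(\beta)$ an integer with $0\le n_\lambda(\beta)<2\beta\cdot(v-\beta)$. If $\theta$ is generic and $N\gg0$, then $\lambda+N\theta$ is distant.

\begin{theorem}\label{translation}
Suppose that $(\lambda,\lambda')$ is degenerate and that $\lambda$ is dominant or distant. Then some integral cut $\beta$ satisfies $n_\lambda(\beta)<0\le n_{\lambda'}(\beta)$.
\end{theorem}

\subsection{Slice quivers}
Let $\Bbbk$ be an algebraically closed field of any characteristic, and let $\eta\in\Bbbk^I$. Let $x=\bigoplus S_j^{\oplus m_j}$ be a semisimple point of $\mu^{-1}(\eta)$, with the $S_j$ simple and pairwise non-isomorphic. The vectors $\beta_j=\dim S_j$ are roots \cite[Theorem 1.2]{CB01}.

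The \emph{slice quiver} $\ul Q$ has vertices $j$ and dimension vector $\ul v=(m_j)$. It has $1-q(\beta_j)$ loops at $j$, and $-(\beta_j,\beta_{j'})\geq 0$ arrows between $j\ne j'$. The summand containing $V_\infty$ serves as the framing vertex. Put $\ul\lambda_j=\lambda\cdot\beta_j$, and define $\ul\theta$ likewise. The map $\iota:\alpha_j\mapsto\beta_j$ preserves the form, the pairing with $\kappa$, and the level.

\begin{lemma}\label{inherit}
The map $\iota$ sends roots to roots and integral cuts to integral cuts. Conditions \eqref{Sigma} and \eqref{flat} pass to the slice, and so do the properties of being dominant and of being distant.
\end{lemma}
\begin{proof}
Simple reflections of $\ul Q$ correspond to reflections in real roots $\beta_j$. So it is enough to consider $\gamma=\iota(\ul\gamma)$ with $\ul\gamma$ in the fundamental region. Discard the $\beta_j$ that do not occur in $\gamma$. Then $(\gamma,\beta_j)\le0$ for all $j$. The support of $\gamma$ is connected, since the supports of the $\beta_j$ are connected and are linked by negative pairings.

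If $(\gamma,\alpha_i)>0$, then $i$ has no loop and no $\beta_j$ equals $\alpha_i$. We may then replace every $\beta_j$ by the root $s_i\beta_j$, which lowers $\gamma$. Eventually $\gamma$ lies in the fundamental region. This proves the claim about roots. The others follow from it and from the inequality $\ul\beta\cdot\ul\gamma\le\iota(\ul\beta)\cdot\iota(\ul\gamma)$ for nonnegative vectors.
\end{proof}

\section{Slices over valued fields}\label{s:slice}
\subsection{Supports}
Let $K$ be a complete discretely valued field of characteristic $0$, with ring of integers $\OO$, uniformizer $\varpi$ and algebraically closed residue field $\Bbbk$. Matrix entries and the corresponding partial derivatives define $\VV^*_\OO\subset D_\OO\subset D_K$. For $0\ne h\in\varpi\OO$, let $W\subset D_K$ be the $\OO$-algebra generated by $h\VV^*_\OO$. Then $W/\varpi W=\Bbbk[\VV]$.

Let $M=D_Km$ with $m\in M^{\lambda'}$. The group scheme $G_\OO$ acts on $M_0=Wm$, fixing $m$. Define
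\[
\overline M=M_0/\varpi M_0,\qquad F_h=\operatorname{Supp}\overline M\subset\VV_\Bbbk .
\]
The unsymmetrized comoment map is defined over $\ZZ$ and acts on $m$ by a character. Hence $F_h$, if nonempty, lies in $\mu^{-1}(\eta)$ for some $\eta\in\Bbbk^I$.

\begin{lemma}\label{torsion}
Suppose $\operatorname{char}\Bbbk>0$. Then $H^1(G_\OO,M_0\otimes\chi)$ is killed by a power of $\varpi$, for every character $\chi$.
\end{lemma}
\begin{proof}
Let $U$ be a $G_\OO$-module, free of finite rank. For some $b$, multiplication by $\varpi^b$ on $U$ factors through a direct sum $U_1$ of dual Weyl modules. The module $\OO[\VV]$ has a good filtration \cite{Do}, and hence so does $W$. Tensor products of modules with good filtrations have good filtrations, and such modules have no higher cohomology \cite[II.4, II.B]{Ja}. Applied to $W\otimes U_1$, this shows that $\varpi^b$ kills $H^{>0}(G_\OO,W\otimes U)$.

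The Rees algebra $\widetilde W$ of the Bernstein filtration is Noetherian of finite global dimension. Resolve the Rees module of $M_0\otimes\chi$ by graded modules of the form $\widetilde W\otimes U$. A high syzygy is projective. Filtering it by the degrees of its generators gives finitely many subquotients of the same form. Setting the Rees parameter to $1$, we see that $M_0\otimes\chi$ is obtained from finitely many modules $W\otimes U$ by extensions and cokernels of injections. The lemma follows.
\end{proof}

\subsection{The slice module}
\begin{proposition}\label{slice}
Suppose $M^\lambda=0$, where $\chi=\lambda-\lambda'\in\ZZ^I$. If $x\in F_h$ has a closed orbit, then $(\ul\lambda,\ul\lambda')$ is degenerate for the slice quiver at $x$.
\end{proposition}
\begin{proof}
\textit{Step 1.} We choose a linear slice. Write $x=\bigoplus U_j\otimes S_j$ and lift each $S_j$ to a representation of the double quiver over $\OO$. This gives a point $\tilde x\in\VV_\OO$ fixed by $H=\prod\GL(U_j)$. Both $\g$ and $\VV$ are direct sums of the $H$-modules $\Hom(U_j,U_{j'})$, and we make the following choices in the multiplicity spaces.

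Choose $\g=\mathfrak h\oplus\mathfrak m$. The map $\xi\mapsto\xi x$ embeds $\mathfrak m_\Bbbk$ in $\VV_\Bbbk$, and its image is isotropic because $\mu(x)$ is central. Lift the image to an isotropic summand $E\cong\mathfrak m$, and choose a dual isotropic summand $E'$. We get an orthogonal decomposition
\[
\VV_\OO=(E\oplus E')\oplus\ul\VV .
\]
Counting multiplicities identifies $\ul\VV$ with the space $T^*\ul R$ of the slice quiver.

Center the coordinates at $\tilde x$. Let $g_1,\dots,g_c\in W$ be the coordinates along $E$, and let $\ul W\subset W$ be the Weyl algebra of $\ul\VV$. The $g_a$ commute with each other and with $\ul W$. Since $H$ fixes $\tilde x$ and $\mathfrak h$ acts on $\mathfrak m$ with trace zero,
\begin{equation}\label{comoment}
\Phi(\xi)-\ul\Phi(\xi)\in\textstyle\sum_ag_aD_K\qquad(\xi\in\mathfrak h).
\end{equation}
Let $C\subset\VV_\Bbbk$ be the zero set of the $g_a$. The map $G\times^HC\to\VV_\Bbbk$ is \'etale at $[1,x]$. Luna's fundamental lemma holds in all characteristics \cite{BR}. It gives $f\in\Bbbk[C]^H$ with $f(x)\ne0$, such that $B=\Bbbk[\VV]^G\to B'=\Bbbk[C_f]^H$ is \'etale and
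\begin{equation}\label{luna}
\Bbbk[G\times^HC_f]=\Bbbk[\VV]\otimes_BB' .
\end{equation}
We extend functions from $C$ to $\VV_\Bbbk$ by projecting along $E$.

\textit{Step 2.} We restrict $M_0$ to the slice. First suppose $\operatorname{char}\Bbbk=p>0$. In $W/\varpi^n$, both $p$ and all inner derivations are nilpotent. So for $e\gg0$, the $p^e$-th power of a lift of a function is central and does not depend on the lift. In particular, it is invariant if the function is. The same holds after localization.

Thus in any characteristic a power of $f$ has an $H$-invariant lift to $W/\varpi^n$, and we can form the Ore localization at it. Put
\[
N_n=(M_0/\varpi^n)_f\Big/\textstyle\sum_ag_a\,(M_0/\varpi^n)_f .
\]
This is an $H$-equivariant $\ul W$-module, with $N_{n+1}/\varpi^n=N_n$ and $N_1=\overline M|_{C_f}$.

The \'etale pullback of $\overline M$ to $G\times^HC_f$ is equivariant, hence flat over $G/H$. Therefore the Koszul complex of the $g_a$ on $\overline M_f$ has no higher homology. It follows that $N_n$ is flat over $\OO/\varpi^n$, and that $\widehat N=\varprojlim N_n$ is torsion-free and $\varpi$-adically separated.

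The image $\ul m\in\widehat N$ of $m$ is nonzero, since it generates $N_1\ne0$ over $\Bbbk[C_f]$. By \eqref{comoment}, $\ul M=\ul D_K\,\ul m\subset\widehat N\otimes K$ is a $\ul\lambda'$-module and $\ul m\in\ul M^{\ul\lambda'}$.

\textit{Step 3.} We show that $\ul M^{\ul\lambda}=0$. Let $E_s$ and $E'_s$ be the Bockstein spectral sequences for the $G$-cohomology of the modules $M_0/\varpi^n\otimes\chi$ and the $H$-cohomology of the modules $N_n\otimes\chi$. The degree $0$ part of page $s$ consists of the invariants modulo $\varpi$ that lift to invariants modulo $\varpi^s$. Restriction gives a morphism $E_s\to E_s'$. Since $G/H$ is affine, Shapiro's lemma, \eqref{luna} and flat base change give
\[
E_1'=E_1\otimes_BB' .
\]
We claim that $E_s'$ vanishes in degree $0$ for some $s$. If $\operatorname{char}\Bbbk=0$, then $s=1$ works, because $M^\lambda=0$ and taking invariants is exact.

Let $\operatorname{char}\Bbbk=p$. Since $M^\lambda=0$, the invariants in $M_0/\varpi^s\otimes\chi$ embed into $H^1(G_\OO,M_0\otimes\chi)$. By Lemma \ref{torsion}, $E_s$ vanishes in degree $0$ for some $s$. By Step 2, for $e\gg0$ the differentials before page $s$ are linear over $B^{p^e}$ and $B'^{\,p^e}$ respectively. As $B\to B'$ is \'etale, $B'=B\otimes_{B^{p^e}}B'^{\,p^e}$. Flatness now gives $E_s'=E_s\otimes_{B^{p^e}}B'^{\,p^e}$, which proves the claim.

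Finally, $\ul M^{\ul\lambda}=\ul D_K^{\chi}\,\ul m$. A nonzero vector of this space can be rescaled to lie in $\widehat N\setminus\varpi\widehat N$. It would then define a nonzero class of degree $0$ on every page $E'_s$, contrary to the claim.
\end{proof}

\section{Modules with finite multiplicities}\label{s:dim}
In this section and the next, $Q$ has no loops and the ground field is $\C$. Let $\Pi$ be the preprojective algebra. The variety $\Lambda_\beta$ of nilpotent $\Pi$-modules of dimension $\beta$ has pure dimension $\beta\cdot\beta-q(\beta)$ \cite{Lu}. Let $M$ be a $\lambda$-module whose singular support, for the Bernstein filtration, lies in $\Lambda_v$. Then $M$ has finite $G$-multiplicities.

\subsection{A trace identity}
Write characters of $G$ as symmetric Laurent polynomials in variables $z_a$, of which $v_i$ belong to the vertex $i$. For a vector $u$ indexed by $I$, let $u_a$ be its component at the vertex of $z_a$, and write $z^u=\prod z_a^{u_a}$. Define a linear functional by $\phi(\operatorname{ch}U)=\dim(M\otimes U)^G$. It is concentrated in degree $0$, and $\phi(z^\chi)=\dim M^{\lambda+\chi}$.

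\begin{lemma}\label{trace}
Let $L=\sum_a(z_a^2\,\partial/\partial z_a+\kappa_az_a)$. Then $\phi\circ L=0$.
\end{lemma}
\begin{proof}
We use a relation of the kind defining the algebras in \cite{GG}. For an arrow $e$, let $x_e$ be its matrix of coordinates and $y_e$ the transposed matrix of derivatives. These are invariant elements of $D\otimes\operatorname{End}V$. Comparing the two orders of the factors with the symmetrized one, we find that the $i$-component of $\sum_e[x_e,y_e]$ is
\[
-\sum_{b,c}\Phi(e_{bc})\otimes e_{cb}-v_i+\tfrac12(v,\alpha_i),
\]
where the $e_{bc}$ are the matrix units of $\mathfrak{gl}(V_i)$.

Let $U$ be irreducible, with highest weight $\nu$ at the vertex $i$. On $(M\otimes V_i\otimes U)^G$, the operator above equals $\kappa_i+\sum e_{cb}^{V_i}\otimes e_{bc}^U$. The last sum acts by $\nu_b-b+1$ on the summand of $V_i\otimes U$ obtained by raising $\nu_b$. These are also the coefficients in the Schur expansion of $\sum z_b^2\,\partial s_\nu/\partial z_b$. Hence $\phi(L\operatorname{ch}U)$ is the trace of a sum of commutators on the finite dimensional space $(M\otimes V\otimes U)^G$.
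\end{proof}

\begin{lemma}\label{irrational}
Let $\tau:\C\to\mathbb Q$ be a $\mathbb Q$-linear map with $\tau(1)=0$ and $\zeta=\tau(\kappa)\in\ZZ^I$. Then $\zeta\cdot v=0$, and $\phi(z^\zeta f)=\phi(f)$ for all $f$.
\end{lemma}
\begin{proof}
The first claim follows from $\kappa\cdot v=q(v)$. Put $p_k=\sum\zeta_az_a^k$. Applying $\tau$ to $\phi(L\operatorname{ch}U)=0$ shows that $\phi$ kills the ideal $(p_1)$. Since $[L,p_k]=kp_{k+1}$, it kills $(p_1,p_2,\dots)$. Modulo this ideal we have $\prod(1-tz_a)^{\zeta_a}=1$. Clear denominators and compare the leading coefficients in $t$. This gives $z^\zeta=1$.
\end{proof}

\subsection{The dimension formula}
Assume now that $\kappa\in\ZZ^I$, and write $\kappa=u-u'$ with $u,u'\in\ZZ_{\ge0}^I$. Let $J_u$ be the injective hull of $\bigoplus S_i^{\oplus u_i}$ in the category of locally nilpotent $\Pi$-modules, where $S_i$ is the simple module at $i$.

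The variety $\Gr_\beta(J_u)$ of submodules of dimension $\beta$ is Nakajima's projective Lagrangian variety \cite{ST}. It is the free quotient by $\GL(\beta)$ of the space of pairs consisting of $x\in\Lambda_\beta$ and a graded map $\C^\beta\to\C^u$ whose kernel contains no nonzero submodule. It is empty or has pure dimension
\[
d(\beta)=u\cdot\beta-q(\beta)=u'\cdot\beta+n_\lambda(\beta).
\]
Each component $Z$ of $\Lambda_v$ gives a component $Y_Z$ of $\Gr_v(J_u)$, or the empty set. The bundle $\mathcal E=\bigoplus\Hom(V_i,\C^{u_i'})$ has rank $d(v)$. It is generated by the sections coming from graded linear maps $J_u\to\C^{u'}$. So
\[
e_Z=\int_{Y_Z}c_{\mathrm{top}}(\mathcal E)\ge0 .
\]

\begin{proposition}\label{dimension}
We have $\dim M^\lambda=\sum_Zm_Ze_Z$, where $m_Z$ is the multiplicity of $Z$ in the characteristic cycle of $M$.
\end{proposition}
\begin{proof}
Put $y_a=z_a^{-1}$ and $\psi(g)=\phi(y^\kappa g)$. The functional $\psi$ is concentrated in $y$-degree $-q(v)$, so it extends to expansions in descending powers of the $y_a$. Lemma \ref{trace} says that $\psi$ kills the image of $\sum\partial/\partial y_a$. By Taylor's formula, $\psi$ is invariant under a simultaneous translation of all the $y_a$. For a symmetric polynomial $g$, we may therefore set
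\[
\Delta(g)=\psi\big(g(y)\,(y-1)^{-u}\big)=\psi\big(g(y+1)\,y^{-u}\big).
\]
The second expression shows that $\Delta(g)$ depends only on the Taylor coefficients of $g$ of order $d(v)$ at $y=1$. Hence $\Delta(g\prod y_a^k)$ is a polynomial in $k\ge0$.

Let $\mathcal G$ be the coherent sheaf, supported on $\Gr_v(J_u)$, obtained by descent from
\[
\gr M\otimes\C[\Hom_I(V,\C^u)]\otimes y^{\kappa-u}.
\]
View $g$ as a class in $K$-theory, and put $X(g)=\chi(\mathcal G\otimes g)$. The line bundle $\prod y_a=\det V^*$ is ample. By Serre vanishing, $X(g\prod y_a^k)$ is computed by $G$-invariants for $k\gg0$. Since $\C[\Hom_I(V,\C^u)]\otimes y^{-u}$ has character $(y-1)^{-u}$, this number equals $\Delta(g\prod y_a^k)$. Both sides are polynomials in $k\ge0$, so $X=\Delta$.

Take $g=(y-1)^{u'}$. Then $\Delta(g)=\psi(y^{-\kappa})=\dim M^\lambda$. On the other hand, $g$ is the Koszul class of $\mathcal E$ times a line bundle. Hence $X(g)=\sum m_Ze_Z$.
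\end{proof}

\section{Submodules and cuts}\label{s:pos}
\subsection{Positivity of Euler numbers}
\begin{proposition}\label{positive}
Let $\kappa\in\ZZ^I$, and let $U$ be a general module in a component $Z$ of $\Lambda_v$.
\begin{enumerate}
\item If $e_Z>0$, then $n_\lambda(\dim U')\ge0$ for all submodules $U'\subset U$.
\item If these inequalities hold and $\lambda$ is dominant or distant, then $e_Z>0$ for a suitable choice of $u$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) A general map $J_u\to\C^{u'}$ kills some member of $Y_Z$. Having a submodule of dimension $\beta=\dim U'$ is a closed condition, so the map also kills a member of $\Gr_\beta(J_u)$. This forces $d(\beta)\ge u'\cdot\beta$.

(2) We begin with an estimate. Fix $U'\in\Gr_\beta(J_u)$ and put $\gamma=v-\beta$. We claim that
\begin{equation}\label{estimate}
\dim\{U_1\in\Gr_v(J_u)\mid U_1\supset U',\ \dim\Hom(U',U_1/U')\le h\}\le d(v)-d(\beta)+h .
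\end{equation}
Indeed, let $T\in\Lambda_\gamma$. The injectivity of $J_u$ and Crawley-Boevey's formula \cite[Lemma 1]{CB00} give
\begin{align*}
\dim\Hom(T,J_u/U')&=u\cdot\gamma-\dim\Hom(T,U')+\dim\Ext^1(T,U')\\
&=u\cdot\gamma-(\beta,\gamma)+\dim\Hom(U',T).
\end{align*}
Now count the pairs consisting of $T$ and an embedding $T\to J_u/U'$, modulo the free action of $\GL(\gamma)$. This proves \eqref{estimate}.

Suppose $\lambda$ is dominant. If $v_i\ge2$, then $\kappa_i\ge0$, and we take $u_i=\kappa_i$. At the other vertices take $u_i\ge\max(1,\kappa_i)$. If $S_i^{\oplus a}\subset U$ with $a>0$, then $a(\kappa_i-a)=n_\lambda(a\alpha_i)\ge0$, so $a\le u_i$. Hence $Y_Z\ne\emptyset$.

Now $\mathcal E$ is a sum of line bundles $V_i^*$ with $v_i=1$. For a set $P$ of such vertices, let $\pi_P$ be the map from $Y_Z$ to a product of projective spaces that records the lines $U_i$, $i\in P$. By \cite[Theorem A]{CCLMZ}, $e_Z>0$ if and only if $\dim\pi_P(Y_Z)\ge\sum_{i\in P}u_i'$ for every $P$. Let $U'\subset U$ be the submodule generated by these lines, and let $\beta=\dim U'$. Every $U_1$ in the same fiber of $\pi_P$ contains $U'$. Moreover $\Hom(U',U_1/U')=0$, because $U_1/U'$ vanishes at the vertices in $P$. By \eqref{estimate},
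\[
\dim\pi_P(Y_Z)\ge d(\beta)\ge u'\cdot\beta\ge\sum_{i\in P}u'_i .
\]

Suppose $\lambda$ is distant. Take $u\ge v$, embed $U$ in $J_u$, and choose a general map $J_u\to\C^{u'}$ that kills $U$. By \eqref{estimate} with $h=\beta\cdot\gamma$, the modules $U_1$ with $\dim(U\cap U_1)=\beta$ form a variety of dimension at most $2\beta\cdot\gamma+d(v)-d(\beta)$. Killing such a $U_1$ imposes $u'\cdot\gamma$ further independent conditions on the map. So those that are killed form a variety of dimension at most $2\beta\cdot\gamma-n_\lambda(\beta)\le0$. We have found a section of $\mathcal E$ whose zero set on $Y_Z$ is finite and nonempty. Hence $e_Z>0$.
\end{proof}

\subsection{The essential inequalities}
The next lemma uses the reflection functors for preprojective algebras, as in \cite{BK}.

\begin{lemma}\label{reflection}
Let $\kappa\in\mathbb R^I$ be arbitrary, and put $n(\gamma)=\kappa\cdot\gamma-q(\gamma)$. Let $T$ be a $\Pi$-module of dimension $\beta\ne0$. Suppose that $n(\beta)=0$ and that $n>0$ on the nonzero proper submodules of $T$. Then $\beta$ is a multiple of a root.
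\end{lemma}
\begin{proof}
We use induction on $\sum\beta_i$. The support of $\beta$ is connected, since otherwise $T$ would have two complementary summands whose levels add up to $0$. If $(\beta,\alpha_i)\le0$ for all $i$, then $\beta$ is a root. So we may assume that $(\beta,\alpha_i)>0$ and $\beta\notin\ZZ\alpha_i$.

Put $a=\dim\Hom(S_i,T)$ and $b=\dim\Hom(T,S_i)$, so that $a+b\ge(\beta,\alpha_i)$. If $a>0$, then $n(a\alpha_i)>0$ gives $\kappa_i>a$. If $b>0$, then $n(\beta-b\alpha_i)>0$ gives $\kappa_i<(\beta,\alpha_i)-b\le a$. Hence exactly one of $a,b$ is nonzero. Passing to the dual module, with the function $\gamma\mapsto n(\beta-\gamma)$, we may assume that $b=0$ and $\kappa_i>a$.

Let $\widetilde T\xrightarrow{f}T_i\xrightarrow{g}\widetilde T$ be the incoming and outgoing maps at $i$, with signs chosen so that $fg=0$. Then $f$ is surjective and $\dim\ker g=a$. Replace $T_i$ by $\ker f$, with incoming map $gf$ and outgoing map the inclusion. This gives a $\Pi$-module $T^*$ of dimension $s_i\beta$. It suffices to show that $T^*$ satisfies the hypothesis for the function $n\circ s_i$.

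Let $P^*\subset T^*$ be a submodule, and let $\widetilde P\subset\widetilde T$ be the corresponding subspace, of dimension $c$. Replacing $P^*_i$ by $f(\widetilde P)$ gives a submodule $P\subset T$. Put $t_0=\dim f(\widetilde P)$ and $t=c-\dim P_i^*$. The inclusions $gf(\widetilde P)\subset P_i^*\subset\widetilde P\cap\ker f$ give $t_0\le t\le c-t_0+a$. We have
\[
n(s_i\dim P^*)=n(\dim P)+(t-t_0)(\kappa_i+c-t-t_0),
\]
and the last factor is positive. So the left hand side is nonnegative. It vanishes only if $t=t_0$ and $P\in\{0,T\}$, that is, only if $P^*\in\{0,T^*\}$.
\end{proof}

\begin{proposition}\label{integral}
Let $M$ be as in Section \ref{s:dim}, with $M^\lambda=0$ and $M^{\lambda'}\ne0$. Suppose that $\kappa_\lambda\in\ZZ^I$ and that $\lambda$ is dominant or distant. Then some cut satisfies $n_\lambda(\beta)<0\le n_{\lambda'}(\beta)$.
\end{proposition}
\begin{proof}
Propositions \ref{dimension} and \ref{positive} give a module $U$ such that the polyhedron
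\[
\mathcal P=\{\nu\in\PP\cap\mathbb R^I\mid n_\nu(\dim U')\ge0\text{ for all }0\ne U'\subsetneq U\}
\]
contains $\lambda'$ but not $\lambda$. By \eqref{flat}, all these inequalities are strict at $2\lambda'$. Join a general interior point of $\mathcal P$ to $\lambda$, and let $\nu$ be the point where the segment leaves $\mathcal P$. All inequalities that are tight at $\nu$ define the same half-space, and they fail at $\lambda$.

The corresponding dimension vectors are positively proportional modulo $v$. Since $v_\infty=1$, there are two possibilities. Either they all vanish at $\infty$ and are proportional, or the same is true of their complements in $v$.

Among the nonzero proper submodules on which $n_\nu$ vanishes, choose a minimal one $U_1$ and a maximal one $U_2$. Apply Lemma \ref{reflection} to $U_1$, and to $U/U_2$ with the function $\gamma\mapsto n_\nu(\dim U_2+\gamma)$. We find that $\dim U_1$ and $v-\dim U_2$ are multiples of roots. The primitive vector on the ray of a root is again a root. Hence $\dim U_2$ is a cut in the first case, and $\dim U_1$ is a cut in the second.
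\end{proof}

\section{Reduction to integral parameters}\label{s:red}
\subsection{The critical radius}
Let $K$ be as in Section \ref{s:slice}, and let $\mathcal J\subset D_K$ be a proper left ideal. Write elements of $D_K$ as combinations of ordered monomials $X^c$ in the standard generators. For $a=1+\sum_{c\ne0}a_cX^c\in\mathcal J$, put $\rho(a)=\min_{c\neq 0}\val(a_c)/|c|$. Let $\rho$ be the supremum of these numbers. It does not change under a finite extension $K'/K$, as one sees by applying a projection $\OO_{K'}\to\OO$ to the coefficients.

\begin{lemma}\label{radius}
If $\rho>0$, then $\rho=\rho(a)$ for some $a$.
\end{lemma}
\begin{proof}
This is the usual finiteness argument for Gr\"obner degenerations over valued fields \cite[Chapter 2]{MS}. For real $s>0$, give the term $a_cX^c$ the weight $\val(a_c)-s|c|$. Let $\ini_s(a)\in\Bbbk[\VV]$ be the sum of the terms of least weight, each coefficient being replaced by its leading $\varpi$-adic coefficient. Commutators raise the weight. So the spans $\ini_s(\mathcal J_{\le N})$ form a homogeneous ideal $\mathcal I_s$ in the polynomial ring $\bigoplus_N\Bbbk[\VV]_{\le N}$. Its Hilbert function is $\dim\mathcal J_{\le N}$, for all $s$.

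In each degree, $\mathcal I_s$ is a piecewise constant function of $s$ with finitely many jumps. So there is a limit ideal as $s$ increases to $\rho\in(0,\infty]$. Being finitely generated, it is contained in $\mathcal I_s$ for all $s<\rho$ close to $\rho$. It therefore equals these $\mathcal I_s$.

Hence there is a single $N$ such that $1\in\ini_s(\mathcal J_{\le N})$ for all these $s$. This means that $\rho$ is already the supremum over $\mathcal J_{\le N}$. There the values $\rho(a)$ lie in a discrete subgroup of $\mathbb Q$. They are bounded above, because $\mathcal J_{\le N}$ is closed and does not contain $1$.
\end{proof}

\subsection{Proof of Theorem \ref{translation}}
Suppose the theorem fails for some quiver and some field of characteristic $0$. Choose a counterexample with $\dim G$ minimal. By \eqref{ideal}, we may assume that the field is $\C$. By Lemma \ref{inherit} and Proposition \ref{slice}, every slice that arises in that proposition is again a counterexample. Minimality then gives the following.
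\begin{equation}\label{minimal}
\text{If $M=D_Km$, $m\in M^{\lambda'}$ and $M^\lambda=0$, then all closed orbits in $F_h$ lie in $\VV_\Bbbk^G$.}
\end{equation}
Here $K$ is any field as in Section \ref{s:slice} with an embedding of $\mathbb Q(\lambda)$.

\textit{Step 1.} We choose a module. For a loop $e$ at a vertex of dimension $n$, write $x_e=\bar x_e+t_e$ and $y_e=\bar y_e+\frac1n\partial/\partial t_e$, with $\bar x_e,\bar y_e$ traceless. Then $D=D_\circ\otimes D(\C^{\text{loops}})$. Start with a module exhibiting degeneracy, and take a simple quotient of the $D_\circ$-module generated by a nonzero vector of weight $\lambda'$. This gives a simple $D_\circ$-module $M_\circ$ with $M_\circ^\lambda=0\ne M_\circ^{\lambda'}$. Put $M=M_\circ\otimes\C[t]$, which is a simple $D$-module.

For $K=\C((h))$, the set $F_h$ is the singular support of $M$. By \eqref{minimal}, the only closed orbit in the singular support of $M_\circ$ is $0$. In particular, $M_\circ^{\lambda'}$ is finite dimensional.

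The commuting operators $\tr(\bar x_e\bar y_e)$ act on $M_\circ^{\lambda'}$. Choose joint eigenvectors $m_-$ and $m_+$ for which the real part of the sum of the eigenvalues is minimal and maximal respectively. Homogeneous invariants of positive degree in $\bar y_e$ kill $m_-$, and those in $\bar x_e$ kill $m_+$.

Put $m=m_-\otimes1$, and let $\mathcal J$ be its annihilator. For every loop, $\mathcal J$ contains $\det y_e$ and is stable under the torus action $(x_e,y_e)\mapsto(sx_e,s^{-1}y_e)$. All these data are defined over a finitely generated field $K_0$, over which $M$ is absolutely simple.

\textit{Step 2.} Embed $K_0$ in any way into a field $K$ as in Section \ref{s:slice}, of residue characteristic $p$. We claim that
\begin{equation}\label{separated}
\textstyle\bigcap_j\varpi^jD_\OO m=0 .
\end{equation}
If $F_h\ne\emptyset$, then by \eqref{minimal} it contains a point at which the loops are scalars and all other arrows vanish. Since $\det y_e\in\mathcal J$, we have $y_e=0$ at this point. The torus actions then give $0\in F_h$.

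Suppose $\rho>0$. By Lemma \ref{radius}, after a finite extension of $K$ we may take $\val h=\rho=\rho(a)$. No element of $\mathcal J$ lies in $1+\varpi W$, so $F_h\ne\emptyset$. But $a\in\mathcal J\cap W$ has constant term $1$, so $0\notin F_h$. This is a contradiction.

Hence $\rho\le0$, which means that $m\notin\varpi D_\OO m$. The left hand side of \eqref{separated} is then a proper submodule of a simple module, and the claim follows. As $\OO$ is complete, $D_\OO m$ meets every finite dimensional subspace in a bounded set.

\textit{Step 3.} All $\kappa_i$ are algebraic integers. Indeed, the unsymmetrized comoment map sends a diagonal matrix unit at $i$ to an element of $D_\ZZ$, which acts on $m$ by a scalar in $-\kappa_i+\ZZ$. By \eqref{separated}, $\kappa_i\in\OO$ for every $p$ and every embedding. This conclusion holds for every counterexample with minimal $\dim G$.

\textit{Step 4.} Every vertex with a loop has dimension $1$. Suppose that $e$ is a loop at a vertex of dimension $n\ge2$, and take $p$ dividing $n$. The vectors
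\[
(\det y_e)^k(\det x_e)^k(m_+\otimes1)=(\det y_e)^k(m_+\otimes t_e^{nk}),\qquad k\ge1,
\]
lie in a fixed multiple of $D_\OO m$. They also lie in a fixed finite dimensional space, since invariants of high degree in $\bar y_e$ kill $m_+$. So they are bounded.

Their value at $t=0$ is $(nk)!\,n^{-nk}m_+$. The $p$-adic order of this coefficient is at most $-\sigma/(p-1)$, where $\sigma$ is the sum of the base $p$ digits of $nk$. As $\sigma$ is unbounded, we have a contradiction.

We may now delete the loops and replace $M$ by $M_\circ$. This preserves \eqref{flat}, the levels, integrality and the hypothesis on $\lambda$. It creates no new roots, hence no new cuts. So we have a minimal counterexample without loops, and a module as in Section \ref{s:dim}.

\textit{Step 5.} We show that $\kappa\in\ZZ^I$. If not, then $\kappa\notin\mathbb Q^I$ by Step 3, and Lemma \ref{irrational} applies with $\zeta\ne0$. For all $t\in\ZZ$ it gives $M^{\lambda+t\zeta}=0$ and $\dim M^{\lambda'+t\zeta}=\dim M^{\lambda'}=:N>0$.

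The algebras $\A_{\lambda'+t\zeta}/D^{-\chi}D^\chi$ are the fibers of a finitely generated $\C[t]$-algebra. The set of $t$ for which the fiber has an $N$-dimensional module is constructible and contains $\ZZ$. So it contains a transcendental $t$, and for this $t$ the pair $(\lambda+t\zeta,\lambda'+t\zeta)$ is degenerate.

We have $(\kappa+t\zeta)\cdot\beta\in\ZZ$ if and only if $\kappa\cdot\beta\in\ZZ$, and in that case $\zeta\cdot\beta=0$. Thus neither the hypothesis on $\lambda$ nor the conclusion of the theorem has changed. The new pair is a minimal counterexample with a transcendental coordinate, contrary to Step 3.

Now every cut is integral, and Proposition \ref{integral} gives the final contradiction. \qed

\section{Localization and ideals}\label{s:loc}
We return to the assumption \eqref{Sigma}.

\subsection{Results from the literature}
We use the following facts.
\begin{enumerate}
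\item[(a)] The category of coherent $\A_\lambda^\theta$-modules is the Serre quotient of the category of $\lambda$-modules by the modules with $\theta$-unstable singular support. The quotient functor sends $\mathcal Q_\lambda$ to $\A_\lambda^\theta$ \cite{BPW,BL}. Since $\theta$ is ample, for a given $M$ and $N\gg0$ we have $M^{\lambda+N\theta}=0$ if and only if $M$ is unstable.
\item[(b)] Let $\A_\PP$ be the family of all $\A_\lambda$. Let $\chi$ be a sufficiently divisible multiple of $\theta$, and let $\mathcal B^\pm$ be the global sections of the quantized line bundles $\pm\chi$. These are HC $\A_\PP$-bimodules. Localization holds at $\lambda+\chi$. It holds at $\lambda$ if and only if the $\mathcal B^\pm$ specialize to mutually inverse Morita equivalences between $\A_\lambda$ and $\A_{\lambda+\chi}$; see \cite[Section 5.3]{BPW} and \cite[Section 2.5]{Lo2}.
\item[(c)] The support in $\PP$ of an HC $\A_\PP$-bimodule is closed \cite[Lemma 2.6]{Lo2}.
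\item[(d)] Each semisimple $x\in\mu^{-1}(\eta)$, $\eta\in\PP$, defines an exact, monoidal, $\C[\PP]$-linear restriction functor to HC bimodules over the slice algebra, pulled back along $\lambda\mapsto\ul\lambda$. It sends $\A_\PP$, the $\mathcal B^\pm$, and the bimodules defined by $D^{\pm\chi}$ to their analogues for the slice. It is compatible with supports \cite[Section 3]{BL}.
\item[(e)] Remove the Weyl algebra factor coming from the traces of the loops. If the remaining variety has positive dimension and $N\gg0$, then localization to $\M^{-\theta}$ kills every finite dimensional $\A_{\lambda+N\theta}$-module \cite[Section 2.6]{Lo2}.
\item[(f)] The algebra $\A_\lambda$ has finite global dimension if and only if $R\Gamma$ is an equivalence \cite{MN1}.
\end{enumerate}

\subsection{Passing to slices}
Fix a generic $\theta$, and consider the condition
\begin{equation}\label{S}
\text{the pairs $(\lambda\pm N\theta,\lambda)$ are not degenerate for all sufficiently divisible $N$.}
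\end{equation}

\begin{lemma}\label{restriction}
The algebra $\A_\lambda$ is simple if and only if \eqref{S} holds. Simplicity and abelian localization both pass to the slice at any semisimple $x\in\mu^{-1}(\eta)$.
\end{lemma}
\begin{proof}
By \eqref{ideal} and (b), condition \eqref{S} and abelian localization each say that certain quotient algebras of $\A_\PP$ have zero fibers at certain points. By (c) and generic freeness, such a quotient is then killed by a polynomial on $\PP$ that does not vanish at the point. By (d), the same polynomial kills its analogue for the slice. So both properties pass to slices.

A simple representation is stable for both $\theta$ and $-\theta$. So the ideals in \eqref{ideal} are nonzero for $\chi=\pm N\theta$ with $N$ sufficiently divisible. Thus simplicity implies \eqref{S}.

Conversely, assume \eqref{S}, and let $\mathcal I$ be a nonzero proper ideal. Restrict at a general point of a component of the support of $\A_\lambda/\mathcal I$. We get a slice of positive dimension, with the Weyl algebra factor removed, whose algebra has a finite dimensional simple module. This module is $M^{\ul\lambda}$ for a simple $\ul\lambda$-module $M$ with finite multiplicities.

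By \eqref{S}, $M^{\ul\lambda+N\ul\theta}$ is nonzero, and so it generates $M$. By (e), $M$ is $(-\ul\theta)$-unstable. Hence $M^{\ul\lambda-N\ul\theta}=0$ for $N\gg0$, contrary to \eqref{S}.
\end{proof}

\begin{proposition}\label{necessary}
Let $\beta$ be an integral cut.
\begin{enumerate}
\item If $\theta\cdot\beta>0$ and $n_\lambda(\beta)<0$, then abelian localization fails for $(\lambda,\theta)$.
\item If $n_\lambda(\beta)\ge0$, then $\A_\lambda$ is not simple.
\end{enumerate}
\end{proposition}
\begin{proof}
Transposition replaces $(\lambda,\theta,\beta)$ by $(-\lambda,-\theta,v-\beta)$ and preserves the level. So we may assume that $\beta_\infty=0$. Write $\beta=k\alpha$ with $\alpha$ a primitive root, and let $m\ge k$ be maximal such that $v-m\alpha$ is a root.

Let $\eta$ be general with $\eta\cdot\alpha=\eta\cdot v=0$. By \cite[Theorem 1.2]{CB01}, there are simple representations with moment $\eta$ of dimensions $\alpha$ and $v-m\alpha$. Lemma \ref{restriction} lets us pass to the corresponding slice. So we may assume that there is a single unframed vertex $\alpha$, with dimension $m$, framing $r$ and $\ell$ loops. Put $t=n_\lambda(\beta)/k$.

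\textit{Case 1.} Suppose that $m=1$, or that $\ell=0$ and $k=m$. By \eqref{Sigma}, $r\ge2m$. Take $\theta\cdot\alpha>0$. Up to a Weyl algebra factor, $\A_\lambda^\theta$ is the microlocalized sheaf of differential operators in the line bundle $\OO(t)$ on $\Gr(m,r)$, with $t\in\ZZ$. For $t<0$ this bundle has no sections, which proves (1). For $t\ge0$ its sections form a nonzero finite dimensional module, which proves (2).

\textit{Case 2.} Suppose $\ell=0$. There is a simple representation of dimension $v-k\alpha$ in $\mu^{-1}(0)$. The slice at its sum with $k$ copies of the simple module at the unframed vertex falls under Case 1.

\textit{Case 3.} Suppose $\ell=1$. We have a quantized Gieseker variety. In the normalization of \cite{Lo1} its parameter is $t$, a rational number with denominator at most $m$. By \cite[Theorems 1.1 and 1.3]{Lo1}, localization for positive $\theta$ fails if $t<0$, and there is a nonzero proper ideal if $t\ge0$.

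\textit{Case 4.} Suppose $\ell\ge2$. Take the sum of pairwise non-isomorphic simple representations of dimensions $\alpha_\infty,k\alpha,\alpha,\dots,\alpha$. In its slice all dimensions are $1$, and $\beta$ becomes a vertex with connected complement. So $\beta$ is still an integral cut. Repeating the first reduction leads to Case 1.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{simple}]
Suppose that all integral cuts have negative level. The parameters $\lambda\pm N\theta$ are distant for $N\gg0$, so Theorem \ref{translation} gives \eqref{S}. By Lemma \ref{restriction}, $\A_\lambda$ is simple. The converse is Proposition \ref{necessary}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first claim of (1) is Proposition \ref{necessary}(1). Consider the condition
\begin{equation}\label{exact}
\text{no integral cut has $\theta\cdot\beta<0$ and $n_\lambda(\beta)\ge0$.}
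\end{equation}
By \eqref{complement}, it follows from admissibility. If it holds, then Theorem \ref{translation} shows that $(\lambda+N\theta,\lambda)$ is not degenerate for $N\gg0$. So $M^\lambda=0$ for every unstable $M$. As $\mathcal Q_\lambda$ is projective, $\Hom(\mathcal Q_\lambda,M)$ is then unchanged in the Serre quotient (a). Thus $\Gamma$ is induced by $M\mapsto M^\lambda$, and it is exact. This proves (1).

Suppose that $(\lambda,\theta)$ is admissible and $\lambda$ is dominant. By Theorem \ref{translation}, $(\lambda,\lambda+N\theta)$ is not degenerate either. So $M^\lambda=0$ if and only if $M$ is unstable. The two categories are then quotients by the same Serre subcategory, and $\Gamma$ is an equivalence. This proves (2).

For (3), choose a generic $\theta$ such that $\theta\cdot\beta>0$ whenever $0<\beta<v$ and $\operatorname{Re}\lambda\cdot\beta>0$. Then \eqref{exact} holds, since $n_\lambda(\beta)\ge0$ implies $\lambda\cdot\beta>0$. So $\Gamma$ is exact. By (f), the global dimension is finite if and only if abelian localization holds, and by (2) this happens if and only if $(\lambda,\theta)$ is admissible.

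By \eqref{exact}, admissibility fails exactly when some integral cut has $n_\lambda(\beta)<0$ and $n_\lambda(v-\beta)<0$. By \eqref{complement}, this is the condition in (3).
\end{proof}

\section{Future work}
We expect Theorem \ref{main} to hold without dominance, but we have not proved this. Section \ref{s:red} does not use dominance. What is missing is therefore Proposition \ref{integral} for an arbitrary integral parameter and a quiver without loops. When $\kappa_i<0$ at a vertex with $v_i\ge2$, the bundle $\mathcal E$ is no longer a sum of line bundles, and our positivity argument breaks down.

It would also be interesting to apply the slices of Section \ref{s:slice} to bimodules. One may hope to reduce the classification of HC bimodules with a given support, begun for flower quivers in \cite{Wu}, to integral parameters.

\end{document}
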